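\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{corollary}[stat]{Corollary}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Hausdorff measure of the contact set for obstacle problems
with a rough Gaussian obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
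\maketitle

\begin{abstract}
We study the obstacle problem for $(-\Delta)^s$, $0<s\le1$, on the
$d$-dimensional torus, when the obstacle is a stationary Gaussian field with
Hurst index $H<2s$. We prove that the contact set has Hausdorff dimension
$\max(d-2s+H,0)$, and that it is finite if $d-2s+H<0$. For $d>2s$ we find the
exact order of the probability that it hits a small ball, and we show that
the contact pressure is comparable to Hausdorff measure on the contact set,
in the gauge $r^{d-2s+H}(\log\log 1/r)^{1/2}$. In particular, an elastic
half-space touches a self-affine random surface on a set of dimension $1+H$,
as predicted by the approximate theories of contact mechanics.
\end{abstract}

\section{Introduction}

Let $\T:=\R^d/\Z^d$, and fix $s\in\,]0,1]$, $H\in\,]0,2s[$ and $F>0$. Let
$\f=\{\f(x)\}_{x\in\T}$ be a continuous, real, centered Gaussian field with
covariance $\sum_{m\in\Z^d}\sigma_m^2e^{2\pi i m\cdot(x-y)}$, where, for some
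$\Lambda\ge1$,
\begin{equation}\label{spec}
 \Lambda^{-1}|m|^{-d-2H}\le\sigma_m^2\le\Lambda|m|^{-d-2H},\qquad m\ne0.
\end{equation}
Consider the obstacle problem
\begin{equation}\label{op}
 u\ge\f,\qquad \mu:=(-\Delta)^su+F\ge0,\qquad
 \operatorname{supp}\mu\subseteq\cC:=\{u=\f\}.
\end{equation}
It has exactly one continuous solution $u$; see Appendix \ref{app}. We call
$\cC$ the \emph{contact set}, $\gamma:=u-\f$ the \emph{gap}, and the measure
$\mu$ the \emph{pressure}. The total mass of $\mu$ is the load $F$.

For $s=1$, this is the classical problem of a loaded membrane lying on an
obstacle. For $d=2$ and $s=1/2$, it describes a linearly elastic half-space
pressed, without friction or adhesion, against a rigid surface of height
$\f$. With the spectrum \eqref{spec}, the latter is the standard model for
the contact of rough solids. We address the question of how large $\cC$ is.

The idea that roughness on all scales governs the true region of contact goes
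back to \textsc{Archard} \cite{Archard}. The computations of
\textsc{Borri-Brunetto, Carpinteri, and Chiaia} \cite{BCC} indicated that
this region is a fractal of zero area. For a one-dimensional Weierstrass
profile, \textsc{Ciavarella, Demelio, Barber, and Jang} \cite{CDBJ} obtained
the dimension $H$ by treating successive scales as separated. For Gaussian
surfaces, the theory of \textsc{Persson} \cite{Persson} predicts that the
area of contact seen at resolution $r$ is of order $r^{1-H}$, which
corresponds to the dimension $1+H$. This exponent is consistent with
simulations such as those of \textsc{Hyun, Pei, Molinari, and Robbins}
\cite{HPMR}. However, its derivation replaces \eqref{op} by an approximate
diffusion equation for the pressure (see \textsc{Manners and Greenwood}
\cite{MG}), and we know of no proof that it is the dimension of $\cC$.

The rigorous results on the dimension that we know of concern the case
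$d=s=1$, on the line. There, \eqref{op} amounts to finding the concave
majorant of $\f(x)-Fx^2/2$, and $\cC$ is the set of regular Lagrangian points
for the inviscid Burgers equation. This set is discrete when $\f$ is Brownian
motion (\textsc{Groeneboom} \cite{Groeneboom}), and has dimension $1/2$ when
$\f$ is integrated Brownian motion (\textsc{Sinai} \cite{Sinai},
\textsc{Bertoin} \cite{Bertoin}). The dimension $H-1$ for integrated
fractional Brownian motion was conjectured in \cite{SAF,Sinai} and proved by
\textsc{Molchan} \cite{Molchan}. These works use the description of $u$ by
tangent lines, which is not available for other values of $(d,s)$.

Set
\begin{equation}
 \alpha:=d-2s+H,\qquad \beta:=2s-H=d-\alpha .
\end{equation}
Our first theorem covers all values of the parameters. It is proved in
Section \ref{sec6}.

\begin{theorem}\label{th:dim}
Almost surely, the Hausdorff dimension and the Minkowski dimension of $\cC$
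are both equal to $\max(\alpha,0)$. If $\alpha<0$, then $\cC$ is a finite set
whose cardinality has finite expectation.
\end{theorem}

When $d>2s$, we can be much more precise. Let $\cH^h$ denote Hausdorff measure
in the gauge
\begin{equation}
 h(r):=r^{\alpha}\big(\log\log(1/r)\big)^{1/2}.
\end{equation}

\begin{theorem}\label{th:exact}
Suppose that $d>2s$. There is a nonrandom constant $C=C(d,s,H,\Lambda)$, which
does not depend on $F$, such that a.s., for all Borel sets $A\subseteq\T$,
\begin{equation}\label{exact}
 C^{-1}\mu(A)\le\cH^h(\cC\cap A)\le C\mu(A).
\end{equation}
\end{theorem}

\begin{theorem}\label{th:hit}
Suppose that $d>2s$. There is $C=C(d,s,H,\Lambda,F)$ with the following
properties.
\begin{itemize}
\item[\textnormal{(a)}] For all $x\in\T$ and $r\in\,]0,1]$,
\[
 C^{-1}r^\beta\le\P\{\cC\cap B(x,r)\ne\varnothing\}\le Cr^\beta .
\]
\item[\textnormal{(b)}] For all $x\in\T$ and $\e\in\,]0,1]$,
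\[
 C^{-1}\e^{\beta/H}\le\P\{\gamma(x)\le\e\}\le C\e^{\beta/H}.
\]
\item[\textnormal{(c)}] For all compact sets $A\subseteq\T$,
$\P\{\cC\cap A\neq\varnothing\}\le C\cH_\beta(A)$, where $\cH_\beta$ is
$\beta$-dimensional Hausdorff measure.
\end{itemize}
\end{theorem}

For the elastic half-space, these theorems read as follows.

\begin{corollary}
Let $d=2$, $s=1/2$ and $0<H<1$.
\begin{itemize}
\item[\textnormal{(a)}] The contact set has dimension $1+H$ a.s.
\item[\textnormal{(b)}] Its Hausdorff measure in the gauge
$r^{1+H}(\log\log1/r)^{1/2}$ lies a.s.\ between $F/C$ and $CF$.
\item[\textnormal{(c)}] The expected area of its $r$-neighborhood is of exact
order $r^{1-H}$, and the expected area on which the gap is at most $\e$ is of
exact order $\e^{(1-H)/H}$.
\end{itemize}
\end{corollary}

We do not determine the exact gauge when $d\le2s$, nor whether the two
measures in \eqref{exact} are proportional.

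The lower bound on the dimension is the easy half of Theorem \ref{th:dim}. It
comes from the classical principle that $u$ is as regular as its obstacle
(\textsc{Caffarelli and Kinderlehrer} \cite{CK}). The difficulty is to bound
$\cC$ from above, since whether a point belongs to $\cC$ depends on the whole
of $\f$. Our argument is this. If a ball of radius $r$ meets $\cC$, then
raising the obstacle on that ball by a multiple of $r^H$ forces it to carry a
load of order $r^\alpha$. Such a shift has bounded Cameron--Martin norm. As
the mean load on the ball is of order $r^d$, the ball can meet $\cC$ only with
probability of order $r^{d-\alpha}$. To obtain the iterated logarithm, we make
a larger shift at one of many scales, and we show that the pressure identifies
the scale that was used. The estimates on $\mu$ are then converted into
\eqref{exact} by the density and covering methods of \textsc{Taylor and
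Wendel} \cite{TW} and \textsc{Talagrand} \cite{Talagrand}.

Section \ref{sec2} contains the deterministic estimates on the pressure. In
Section \ref{sec3} we bound hitting probabilities from above. Section
\ref{sec4} contains the lower bounds and the proof of Theorem \ref{th:hit}.
Theorem \ref{th:exact} is proved in Section \ref{sec5}. In Section \ref{sec6}
we treat the case $d<2s$ and prove Theorem \ref{th:dim}. Appendix \ref{app}
gives the basic properties of \eqref{op}.

We end with some notation. The closed ball of center $x$ and radius $r$ is
$B(x,r)$, and $B(r):=B(0,r)$. We write $\osc f:=\max f-\min f$. Constants
$c,C,c_1,\dots$ are positive and depend only on $(d,s,H,\Lambda)$. A subscript
$F$ allows dependence on $F$ as well. The radius $r_F\le1/8$ is so small that
$Fr_F^\beta\le1$, and we will decrease it finitely many times. For $r>0$, put
\begin{equation}
 \kappa(r):=\begin{cases}\log(2+1/r)&\text{if $d=2s$},\\ 1&\text{otherwise},\end{cases}
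 \qquad\qquad \omega(r):=r^\beta\kappa(r).
\end{equation}
Because $\kappa$ is nonincreasing,
\begin{equation}\label{doubling}
 \omega(R)\le(R/r)^\beta\omega(r)\qquad\text{for }R\ge r.
\end{equation}
Adding a constant to $\f$ changes neither $\gamma$ nor $\mu$, so we assume
that $\sigma_0=1$.

\section{Deterministic Bounds on the Pressure}\label{sec2}

In this section, $\f$ is an arbitrary continuous function. Let
$P_t:=\exp(-t(-\Delta)^s)$. Its kernel $p_t$ is the periodization of an
isotropic $2s$-stable density, which is continuous and strictly positive. By
scaling,
\begin{equation}\label{kernel}
 p_t(x)\ge cr^{-d}\qquad\text{if } |x|\le2r\text{ and }
 \tfrac12r^{2s}\le t\le r^{2s}.
\end{equation}
We show in Appendix \ref{app} that the map $\f\mapsto u$ preserves order, and
commutes with translations and with the addition of constants, and that
\begin{equation}\label{super}
 P_tu\le u+Ft\qquad\text{for all }t>0.
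\end{equation}
In particular, the gaps of two obstacles $\f$ and $\f'$ satisfy
\begin{equation}\label{lip}
 \|\gamma-\gamma'\|_\infty\le2\|\f-\f'\|_\infty .
\end{equation}

Define the energy form
$\cE(f,g):=\sum_m|2\pi m|^{2s}\hat f(m)\overline{\hat g(m)}$, and let
$\cE(f):=\cE(f,f)$. For continuous $f$,
\begin{equation}\label{green}
 \cE(f,u)=\int f\,d\mu-F\int f\,dx,
\end{equation}
provided that $f=u$ or $\cE(f)<\infty$. To see this, replace $f$ by $P_tf$ and
let $t\downarrow0$. Since $u=\f$ on the support of $\mu$, and $u\ge\f$
everywhere, the case $f=u$ gives
\begin{equation}\label{energyu}
 \cE(u)\le F\osc\f .
\end{equation}

Fix a smooth function $\chi:\R^d\to[0,1]$ that equals $1$ on the unit ball and
vanishes outside the ball of radius $2$. For $r\le1/8$, define functions on
$\T$ by
\begin{equation}
 \chi_r(x):=\chi(x/r),\qquad \psi_r:=r^H\chi_r .
\end{equation}
Then $|\hat\chi_r(m)|\le C_Nr^d(1+r|m|)^{-N}$ for every $N$, and hence
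\begin{equation}\label{energychi}
 \cE(\chi_r)\le Cr^{d-2s}.
\end{equation}
We measure the roughness of the obstacle at scale $r$ by
\begin{equation}
 D_r\f:=r^{-H}\big(\f-P_{r^{2s}}\f\big),\qquad Z_r:=\max_{B(r)}|D_r\f| .
\end{equation}

\begin{lemma}\label{lem:upper}
If $r\le r_F$ and $\cC$ meets $B(r)$, then
\begin{equation}
 \mu(B(r))\le Cr^\alpha(Z_r+1),\qquad
 r^{-d}\int_{B(r)}\gamma\,dx\le Cr^H(Z_r+1).
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\cC\cap B(r)$ and $t:=r^{2s}$, so that $Ft\le r^H$. By \eqref{super},
and because $u(x)=\f(x)$ and $u\ge\f$,
\begin{equation}\begin{split}
 \int_{t/2}^tP_\tau\mu(x)\,d\tau&=P_{t/2}u(x)-P_tu(x)+\tfrac12Ft\\
 &\le\f(x)-P_t\f(x)+Ft\le r^H(Z_r+1).
\end{split}\end{equation}
By \eqref{kernel}, the left-hand side is at least $cr^{2s-d}\mu(B(r))$.
Similarly, $P_t\gamma(x)\le\f(x)+Ft-P_t\f(x)\le r^H(Z_r+1)$. The second bound
follows from \eqref{kernel}, as $\gamma\ge0$.
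\end{proof}

The next lemma describes what happens when the obstacle is raised.

\begin{lemma}\label{lem:raise}
Let $f\ge0$ be smooth, let $u',\mu',\cC'$ correspond to $\f':=\f+f$, and set
$w:=u'-u$.
\begin{enumerate}
\item[\textnormal{(1)}] We have $0\le w\le\max f$ on $\T$, and $w\le f$ on
$\cC'$. If $x\in\cC$ and $f(x)=\max f$, then $x\in\cC'$ and $w(x)=\max f$.
\item[\textnormal{(2)}] $\cE(w)\le\int f\,d(\mu'-\mu)\le\cE(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\f\le\f'\le\f+\max f$, we have $0\le w\le\max f$. On $\cC'$,
$w=\f'-u\le f$. If $x\in\cC$ and $f(x)=\max f$, then
$u'(x)\le u(x)+\max f=\f'(x)$. This proves (1).

Next, $w-f=\gamma'-\gamma$, and
\begin{equation}\label{compl}
 \int(\gamma'-\gamma)\,d(\mu'-\mu)=-\int\gamma\,d\mu'-\int\gamma'\,d\mu\le0.
\end{equation}
By \eqref{green},
$\cE(w)=\int w\,d(\mu'-\mu)\le\int f\,d(\mu'-\mu)=\cE(f,w)$. The
Cauchy--Schwarz inequality now gives $\cE(w)\le\cE(f)$, and then
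$\cE(f,w)\le\cE(f)$.
\end{proof}

We can now show that raising the obstacle near a point of small gap creates
pressure.

\begin{proposition}\label{pr:push}
Suppose that $d\ge2s$. There is $C_0$ with the following property. Assume that
$r\le r_F$ and
\begin{equation}\label{pushhyp}
 \min_{B(r)}\gamma\le r^H,\qquad \osc\f\le3\log(1/r),\qquad
 C_0(Z_r+2)\le a\le r^{-H}.
\end{equation}
Then the pressure $\mu'$ of the obstacle $\f+a\psi_r$ satisfies
\begin{equation}
 \mu'(B(2r))\ge\begin{cases}c_1\,a\,r^\alpha&\text{if $d>2s$},\\
 c_F\,a\,r^\alpha/\kappa(r)&\text{if $d=2s$}.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{lem:raise}, with $f=a\psi_r$. Put
$t:=r^{2s}$, $b:=ar^H\le1$ and $q:=\mu'(B(2r))\le F$. By that lemma,
\begin{equation}\label{bq}
 \cE(w)\le bq,\qquad \int w\,d\mu'\le bq .
\end{equation}
Choose $x\in B(r)$ with $\gamma(x)\le r^H$. By \eqref{kernel},
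$P_t\psi_r(x)\ge c_0r^H$ for some $c_0$, and we take $C_0:=2/c_0$. It follows
from $u'\ge\f+a\psi_r$ and \eqref{super} that
\begin{equation}\label{wlow}
 P_tw(x)\ge P_t\f(x)+c_0b-u(x)-Ft\ge c_0b-r^H(Z_r+2)\ge\tfrac12c_0b.
\end{equation}

We now bound $P_tw(x)$ from above. Let $\bar w:=\int w\,dx$. By the
Cauchy--Schwarz inequality,
\begin{equation}
 |P_tw(x)-\bar w|^2\le\cE(w)\sum_{m\ne0}
 \frac{e^{-2t|2\pi m|^{2s}}}{|2\pi m|^{2s}}\le Cbq\,r^{2s-d}\kappa(r).
\end{equation}
By \eqref{green}, \eqref{energyu} and \eqref{bq},
\begin{equation}
 F\bar w=\int w\,d\mu'-\cE(w,u')\le bq+\big(bq\,F(\osc\f+1)\big)^{1/2}.
\end{equation}
Since $bq\le F$, this implies that $\bar w^2\le4bq(\osc\f+1)/F$. Together with
\eqref{wlow}, these bounds yield
\begin{equation}
 b\le Cq\left(r^{2s-d}\kappa(r)+\frac{3\log(1/r)+1}{F}\right).
\end{equation}
If $d>2s$, the parenthesis is at most $2r^{2s-d}$, once $r_F$ is small enough.
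If $d=2s$, it is at most $C_F\kappa(r)$. As $br^{d-2s}=ar^\alpha$, the
proposition follows.
\end{proof}

\section{Upper Bounds on Hitting Probabilities}\label{sec3}

From now on, $\f$ is the Gaussian field of the Introduction, and events are
identified with Borel subsets of $C(\T)$. The pair $(\gamma,\mu)$ is
stationary. In particular, $\E\mu(A)=F|A|$ for every Borel set $A$.

We use two standard facts on Gaussian measures \cite{Bogachev,LT}. The first is
the Cameron--Martin formula. If $\ell$ belongs to the Gaussian space generated
by $\f$, and $\zeta(x):=\Cov(\ell,\f(x))$, then for every event $A$,
\begin{equation}\label{CM}
 \E[e^{\ell};A]=e^{\Var(\ell)/2}\,\P\{\f+\zeta\in A\}.
\end{equation}
The second is Borell's inequality. If $N$ is the a.s.\ finite supremum of a
separable centered Gaussian family whose variances are at most $v$, then
$\P\{N>\E N+\theta\}\le e^{-\theta^2/(2v)}$. For instance,
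\begin{equation}\label{osc}
 \P\{\osc\f>\theta\}\le Ce^{-c\theta^2}.
\end{equation}

Define
\begin{equation}
 \xi_r:=\sum_m\sigma_m^{-2}\,\overline{\hat\psi_r(m)}\,\hat\f(m),
 \qquad W_r:=Z_r+|\xi_r|,
\end{equation}
so that $\Cov(\xi_r,\f(x))=\psi_r(x)$. Write $\f=\sum_{j\ge0}\f_j$, where
$\f_0$ is the constant term and $\f_j$ contains the frequencies
$2^{j-1}\le|m|<2^j$. The $\f_j$ are independent. Let $\xi_{r,j}$ be the
corresponding parts of $\xi_r$, and set $\delta:=\min(H,\beta)$.

Suppose that $2^{-n-1}<r\le2^{-n}$. On the frequencies of $\f_j$, the Fourier
multiplier of $D_r$ is bounded by
\begin{equation}\label{mult}
 Cr^{-H}\min\big(1,(r2^j)^{2s}\big)\le C2^{jH}2^{-\delta|j-n|}.
\end{equation}
Also, $\Var(\xi_{r,j})\le C_N(r2^j)^{2d+2H}(1+r2^j)^{-N}$ for every $N$, by
\eqref{spec}. Therefore,
\begin{equation}\label{shell}
 \Var(D_r\f_j(x))+\Var(\xi_{r,j})\le C2^{-2\delta|j-n|}.
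\end{equation}
In particular, $\Var(\xi_r)\le2C_1$ for some $C_1$. By \eqref{CM} with
$\ell=-a\xi_r$, if $a\ge0$ and $|\xi_r|\le\theta$ on $A$, then
\begin{equation}\label{shift}
 \P(A)\le e^{a\theta+C_1a^2}\,\P(A+a\psi_r).
\end{equation}

For $r>0$, consider
\begin{equation}
 \Gamma_r:=\Big\{\min_{B(r)}\gamma\le r^H\Big\},\qquad
 M_r:=\sup_{R\ge r}\frac{\P(\Gamma_R)}{\omega(R)}<\infty .
\end{equation}
The events $\Gamma_r$ increase with $r$, and $\Gamma_r$ occurs whenever $\cC$
meets $B(r)$. They are rare, so the tail of $W_r$ does not by itself control
$W_r$ on $\Gamma_r$. The following lemma provides this control.

\begin{lemma}\label{lem:tail}
For all $r\le1/8$ and $\theta\ge0$,
\begin{align}
 \P(\Gamma_r\cap\{W_r>\theta\})&\le Ce^{-c\theta^2}M_r\,\omega(r),\label{tail1}\\
 \P\{W_r>\theta\}&\le Ce^{-c\theta^2}.\label{tail2}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho\ge r$. Suppose that $\ell$ belongs to the Gaussian space of $\f$, and
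that
\begin{equation}\label{local}
 \Var(\ell)\le C,\qquad \sup_y|\Cov(\ell,\f(y))|\le C\rho^H .
\end{equation}
For $\lambda\in\R$, let $R:=(1+2C|\lambda|)^{1/H}\rho$. By \eqref{CM},
\eqref{lip} and \eqref{doubling},
\begin{equation}
 \E[e^{\lambda\ell};\Gamma_\rho]\le e^{C\lambda^2/2}\,\P(\Gamma_R)
 \le C'e^{C'\lambda^2}M_r\,\omega(\rho).
\end{equation}
We integrate in $\lambda$ against a centered Gaussian law of small variance,
and use $\Gamma_r\subseteq\Gamma_\rho$. This gives
\begin{equation}\label{expsq}
 \E[e^{c\ell^2};\Gamma_r]\le CM_r\,\omega(\rho).
\end{equation}
The choice $\ell=\xi_r$, $\rho=r$ proves \eqref{tail1} with $|\xi_r|$ in place
of $W_r$.

We turn to $Z_r$. Let $2^{-n-1}<r\le2^{-n}$, and for $j\ge1$ set
\[
 f_j:=2^{\delta|j-n|}D_r\f_j,\qquad S_j:=\max_{B(r)}|f_j| .
\]
By \eqref{spec} and \eqref{mult}, for all $x$ and all multi-indices $\eta$
with $|\eta|\le d$, the variable $2^{-j|\eta|}\partial^\eta f_j(x)$ satisfies
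\eqref{local} with $\rho=\max(r,2^{-j})$. For this $\rho$,
$\omega(\rho)\le C2^{\beta|j-n|}\omega(r)$.

By Sobolev's inequality, the maximum of $f_j^2$ on a ball of radius $2^{-j}$ is
at most $C$ times the average of
$\sum_{|\eta|\le d}(2^{-j|\eta|}\partial^\eta f_j)^2$ on that ball. The ball
$B(r)$ is covered by at most $C2^{d|j-n|}$ such balls. Jensen's inequality and
\eqref{expsq} therefore show that
\begin{equation}
 \E[e^{cS_j^2};\Gamma_r]\le C2^{(d+\beta)|j-n|}M_r\,\omega(r).
\end{equation}
Now $Z_r\le\sum_j2^{-\delta|j-n|}S_j$. Hence, if $Z_r>\theta$, then
$S_j>c\theta(1+|j-n|)$ for some $j$. It follows that
\begin{equation}
 \P(\Gamma_r\cap\{Z_r>\theta\})\le CM_r\,\omega(r)
 \sum_{i\ge0}2^{(d+\beta)i}e^{-c\theta^2(1+i)^2}.
\end{equation}
This proves \eqref{tail1} when $\theta$ exceeds a constant. For smaller
$\theta$, it follows from $\P(\Gamma_r)\le M_r\omega(r)$.

To prove \eqref{tail2}, repeat the argument, with \eqref{expsq} replaced by the
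bound $\E e^{c\ell^2}\le C$.
\end{proof}

\begin{proposition}\label{pr:UB}
Suppose that $d\ge2s$. Then $\P(\Gamma_r)\le C_F\,\omega(r)$ for all $r>0$.
Consequently, for $r\le1/8$ and $\theta\ge0$,
\begin{equation}\label{tail3}
 \P(\Gamma_r\cap\{W_r>\theta\})\le C_F\,e^{-c\theta^2}\omega(r).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\theta$ so that the factor $Ce^{-c\theta^2}$ in \eqref{tail1} is at most
$1/2$. Let $a:=C_0(\theta+2)$, and decrease $r_F$ so that $ar_F^H\le1$. For
$r\le r_F$, consider
\begin{equation}
 A:=\Gamma_r\cap\{W_r\le\theta\}\cap\{\osc\f\le3\log(1/r)\}.
\end{equation}
By Proposition \ref{pr:push}, every obstacle in $A+a\psi_r$ has a pressure that
gives mass at least $c_Fr^\alpha/\kappa(r)$ to $B(2r)$. By \eqref{shift} and
Markov's inequality,
\begin{equation}
 \P(A)\le C\,\P(A+a\psi_r)\le C_F\,\frac{\E\mu(B(2r))}{r^\alpha/\kappa(r)}
 \le C_F\,\omega(r).
\end{equation}
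Together with \eqref{osc} and \eqref{tail1}, this shows that
\begin{equation}
 \frac{\P(\Gamma_r)}{\omega(r)}\le C_F+\frac12M_r .
\end{equation}
The same inequality holds trivially for $r>r_F$. Because $M_R\le M_r$ for
$R\ge r$, we obtain $M_r\le C_F+\frac12M_r$. Since $M_r$ is finite,
$M_r\le2C_F$. Now \eqref{tail3} follows from \eqref{tail1}.
\end{proof}

\section{Lower Bounds on the Contact Set}\label{sec4}

Let $r_n:=2^{-n}$. For each $n$, fix a set $G_n\subset\T$ of at most
$Cr_n^{-d}$ points such that the balls $B(z,r_n)$, $z\in G_n$, cover $\T$.

\begin{proof}[Proof of Theorem \ref{th:hit}]
By stationarity, we can take $x=0$. The upper bounds in (a) and (b) follow from
Proposition \ref{pr:UB}, with $r=\e^{1/H}$ in (b). By monotonicity, it is
enough to prove the lower bounds for small $r$ and $\e$.

By Lemma \ref{lem:upper} and \eqref{tail3},
\begin{equation}
 \E\big[\mu(B(r))^2\big]\le Cr^{2\alpha}\,\E[(W_r+1)^2;\Gamma_r]
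 \le C_Fr^{2\alpha+\beta}.
\end{equation}
Also, $\E\mu(B(r))=cFr^d$. The Cauchy--Schwarz inequality gives
$\P\{\mu(B(r))>0\}\ge c_Fr^{2d-2\alpha-\beta}=c_Fr^\beta$, and (a) follows.

By (a) and \eqref{tail3}, there is $\theta_F$ such that, with probability at
least $c_Fr^\beta$, $\cC$ meets $B(r)$ and $Z_r\le\theta_F$. On this event,
Lemma \ref{lem:upper} implies that $\gamma\le C_Fr^H$ on at least half of
$B(r)$. By Fubini's theorem and stationarity,
$\P\{\gamma(0)\le C_Fr^H\}\ge c_Fr^\beta$. This proves (b).

Part (c) is obtained from (a) by the usual covering argument, as in
\textsc{Dalang, Khoshnevisan, and Nualart} \cite[Theorem 3.1]{DKN}. Namely, if
$A\subseteq\bigcup_iB(x_i,\rho_i)$, then $\cC$ meets $A$ with probability at
most $C_F\sum_i\rho_i^\beta$, and we take the infimum over all such covers.
\end{proof}

\begin{proposition}\label{pr:LB}
\begin{enumerate}
\item[\textnormal{(1)}] If $\alpha>0$, then $\cC$ has Hausdorff dimension at
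least $\alpha$ a.s.
\item[\textnormal{(2)}] If $d>2s$, then a.s., $\mu(A)\le C\cH^h(\cC\cap A)$ for
all Borel sets $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{tail2}, stationarity, and the Borel--Cantelli lemma, a.s.,
$\|D_{r_n}\f\|_\infty\le C\sqrt n$ for all large $n$. Lemma \ref{lem:upper},
applied to translates of $\f$, then shows that
$\mu(B(x,r_n))\le Cr_n^\alpha\sqrt n$ for all $x$ and all large $n$. Since
$\mu(\cC)=F>0$, (1) follows from the mass distribution principle.

For (2), let $K\ge1$ and $U_n:=\{x:\mu(B(x,r_n))>Kh(r_n)\}$. If $U_n$ meets
$B(z,r_n)$, then $\mu(B(z,2r_n))>Kh(r_n)$. We sum over $z\in G_n$, and use
stationarity, Lemma \ref{lem:upper} and \eqref{tail3}. For large $n$, this
gives
\begin{equation}\begin{split}
 \E\mu(U_n)&\le Cr_n^{\alpha-d}\,
 \E\Big[W_{2r_n}+1\,;\ \Gamma_{2r_n}\cap
 \big\{W_{2r_n}+1>cK\sqrt{\log n}\big\}\Big]\\
 &\le C_F\,n^{-cK^2}.
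\end{split}\end{equation}
Choose $K$, independently of $F$, so that this is summable. Then a.s.,
$\mu$-almost every $x$ lies in only finitely many $U_n$, and therefore
\begin{equation}\label{density}
 \limsup_{r\downarrow0}\frac{\mu(B(x,r))}{h(r)}\le CK .
\end{equation}
By the density theorem of \textsc{Rogers and Taylor} \cite{RT}, if
\eqref{density} holds at every point of a Borel set $A'$, then
$\mu(A')\le C'K\cH^h(A')$. Take for $A'$ the set of points of $\cC\cap A$ at
which \eqref{density} holds.
\end{proof}

\section{The exact Hausdorff measure}\label{sec5}

Throughout this section, $d>2s$. Our aim is to show that near most points of
$\cC$, there is a scale $r$ at which the pressure has mass at least $ch(r)$.
We first show that $W_{r_k}$ is bounded at most scales, outside an event that
is much rarer than $\Gamma_{r_n}$.

\begin{lemma}\label{lem:most}
There is $C_2$ such that for all $n\ge6$, the event
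\begin{equation}
 \Omega_n:=\Big\{\sum_{n/2\le k\le n}W_{r_k}^2\le C_2n\Big\}\cap\{\osc\f\le n\}
\end{equation}
satisfies $\P(\Omega_n^c)\le Cr_n^{\beta+1}$.
\end{lemma}

\begin{proof}
Let $N^2:=\sum_{n/2\le k\le n}(Z_{r_k}^2+\xi_{r_k}^2)$. By \eqref{tail2},
$\E N\le C\sqrt n$. Moreover, $N$ is the supremum of the Gaussian variables
\[
 \sum_k\big(a_kD_{r_k}\f(x_k)+b_k\xi_{r_k}\big),\qquad
 x_k\in B(r_k),\quad \sum_k(a_k^2+b_k^2)\le1 .
\]
By \eqref{shell} and the independence of the $\f_j$, each of them has variance
at most
\begin{equation}
 C\sum_j\Big(\sum_k(|a_k|+|b_k|)2^{-\delta|j-k|}\Big)^2\le C',
\end{equation}
where we have used Young's inequality. The lemma follows from Borell's
inequality and \eqref{osc}.
\end{proof}

Let $J$ be a positive integer, to be chosen below in terms of
$(d,s,H,\Lambda)$. Let $I_n$ be the set of multiples of $J$ in $[n/2,n]$. With
$C_1$ as in \eqref{shift} and $c_1$ as in Proposition \ref{pr:push}, set
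\begin{equation}
 a_n:=\Big(\frac{\log n}{4C_1}\Big)^{1/2}.
\end{equation}
We say that a point $z$ is \emph{$n$-bad} if $\cC$ meets $B(z,r_n)$ and
\begin{equation}\label{bad}
 \mu(B(z,4r_k))\le\tfrac12c_1a_nr_k^\alpha\qquad\text{for all }k\in I_n .
\end{equation}

\begin{proposition}\label{pr:bad}
One can choose $J$ so that for all large $n$ and all $z$,
\[
 \P\{z\text{ is $n$-bad}\}\le C_F\,n^{-1/2}r_n^\beta .
\]
\end{proposition}

\begin{proof}
Let $A$ be the event that $0$ is $n$-bad and $\Omega_n$ occurs. By stationarity
and Lemma \ref{lem:most}, it suffices to bound $\P(A)$. Let
$\theta:=(6JC_2)^{1/2}$, and for $k\in I_n$, define
\begin{equation}
 A_k:=A\cap\{W_{r_k}\le\theta\},\qquad A_k':=A_k+a_n\psi_{r_k}.
\end{equation}
For large $n$, the set $I_n$ has at least $n/(3J)$ elements. On $\Omega_n$, at
most $n/(6J)$ of them satisfy $W_{r_k}>\theta$. Hence, by \eqref{shift},
\begin{equation}\label{sumk}
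 \frac{n}{6J}\,\P(A)\le\sum_{k\in I_n}\P(A_k)
 \le e^{a_n\theta}\,n^{1/4}\sum_{k\in I_n}\P(A_k').
\end{equation}

The function $\psi_{r_k}$ is equal to its maximum on $B(r_n)$. By Lemma
\ref{lem:raise}(1), the contact set of every obstacle in $A_k'$ still meets
$B(r_n)$. Thus $A_k'\subseteq\Gamma_{r_n}$.

We claim that the sets $A_k'$, $k\in I_n$, are disjoint. Let $k<l$ belong to
$I_n$. For large $n$, every obstacle in $A_k$ satisfies \eqref{pushhyp} with
$r=r_k$ and $a=a_n$; note that $n\le3\log(1/r_k)$. By Proposition
\ref{pr:push}, the pressure $\mu'$ of any obstacle in $A_k'$ satisfies
\begin{equation}\label{big}
 \mu'(B(2r_k))\ge c_1a_nr_k^\alpha .
\end{equation}
Now consider an obstacle $\f'=\f+a_n\psi_{r_l}$ in $A_l'$, where $\f\in A_l$.
Let $\mu'$ and $\mu$ be the two pressures, and let $w:=u'-u$. By
\eqref{green}, Lemma \ref{lem:raise}(2) and \eqref{energychi},
\begin{equation}\begin{split}
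 \int\chi_{2r_k}\,d(\mu'-\mu)=\cE(\chi_{2r_k},w)
 &\le\cE(\chi_{2r_k})^{1/2}\,\cE(a_n\psi_{r_l})^{1/2}\\
 &\le Ca_nr_k^{d-2s}r_l^H\le C2^{-JH}a_nr_k^\alpha .
\end{split}\end{equation}
Choose $J$ so that $C2^{-JH}\le c_1/4$. Since $\mu$ satisfies \eqref{bad} at
$z=0$,
\begin{equation}
 \mu'(B(2r_k))\le\mu(B(4r_k))+\tfrac14c_1a_nr_k^\alpha
 \le\tfrac34c_1a_nr_k^\alpha .
\end{equation}
This is incompatible with \eqref{big}, and the claim is proved.

The last sum in \eqref{sumk} is therefore at most $\P(\Gamma_{r_n})$, which is
at most $C_Fr_n^\beta$ by Proposition \ref{pr:UB}. Because
$e^{a_n\theta}\le n^{1/4}$ for large $n$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exact}]
The first inequality in \eqref{exact} is Proposition \ref{pr:LB}(2). For the
second, let $N_n$ be the number of $n$-bad points in $G_n$. By Proposition
\ref{pr:bad},
\begin{equation}
 \E\big[N_nh(2r_n)\big]\le C_F\Big(\frac{\log n}{n}\Big)^{1/2}.
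\end{equation}
By Fatou's lemma, $\liminf_nN_nh(2r_n)=0$ a.s. Fix an outcome for which this
holds, and let $A\subseteq\T$ be compact.

The set $\cC\cap A$ is covered by those balls $B(z,r_n)$, $z\in G_n$, that meet
it. If such a center $z$ is not $n$-bad, then \eqref{bad} fails for some
$k\in I_n$. As $\log\log(1/r_k)\le\log n$, the ball $B_z:=B(z,4r_k)$ satisfies
\begin{equation}
 h(24r_k)\le C\mu(B_z).
\end{equation}
By Vitali's lemma, there is a disjoint subfamily of the $B_z$ whose triples
cover all the $B_z$. These triples, together with the balls $B(z,r_n)$ with
$n$-bad centers, cover $\cC\cap A$. The sum of the values of $h$ at their
diameters is at most
\begin{equation}
 C\mu\big\{x:\operatorname{dist}(x,A)\le5\cdot2^{-n/2}\big\}+N_nh(2r_n).
\end{equation}
Letting $n\to\infty$ along a suitable subsequence, we find that
$\cH^h(\cC\cap A)\le C\mu(A)$, where $C$ does not depend on $F$.

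In particular, the restriction of $\cH^h$ to $\cC$ is a finite Borel measure.
By inner regularity, the inequality extends from compact sets to Borel sets.
\end{proof}

\section{The case $d<2s$}\label{sec6}

In this case, $d=1$ and $s>1/2$. Proposition \ref{pr:push} is no longer
available, because a local rise of the obstacle can lift $u$ on a long interval
without creating much pressure. We count pairs of contact points instead. The
tool is Gaussian integration by parts, which \textsc{Meyer and Woodroofe}
\cite{MW} used in a similar way to count active constraints in
shape-restricted regression.

For $r\le2^{-6}$, let $\Theta(z,r)$ be the event that $\cC$ meets both $B(z,r)$
and $\{y:3r\le|y-z|\le9r\}$.

\begin{lemma}\label{lem:pair}
If $d=1$ and $s>1/2$, then
$\P(\Theta(z,r))\le C_F\,r^{1-\alpha}\sqrt{\log(1/r)}$.
\end{lemma}

\begin{proof}
We can take $z=0$. Write $\f=\f^\circ+\tau\psi_r$, where
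$\tau:=\xi_r/\Var(\xi_r)$. Then $\tau$ is independent of $\f^\circ$. Fix
$\f^\circ$. For $t\in\R$, let $u_t$ and $\mu_t$ correspond to the obstacle
$\f^\circ+t\psi_r$, and put $q(t):=\int\chi_r\,d\mu_t$. Let $S$ be the set of
$t$ for which this obstacle belongs to $\Theta(0,r)$.

For $t>t'$ and $w:=u_t-u_{t'}$, Lemma \ref{lem:raise}(2) gives
\begin{equation}\label{qq}
 \cE(w)\le(t-t')r^H\big(q(t)-q(t')\big)\le(t-t')^2\cE(\psi_r).
\end{equation}
Hence $q$ is nondecreasing and Lipschitz.

Suppose that $t,t'\in S$. Choose a contact point $x\in B(r)$ for $t'$, and a
contact point $y$ for $t$ with $3r\le|y|\le9r$. By Lemma \ref{lem:raise}(1),
$w(x)=(t-t')r^H$ and $w(y)=0$. On the other hand, since $1/2<s\le1$,
\begin{equation}
 |w(x)-w(y)|^2\le\cE(w)\sum_{m\ne0}
 \frac{|e^{2\pi imx}-e^{2\pi imy}|^2}{|2\pi m|^{2s}}\le Cr^{2s-1}\cE(w).
\end{equation}
By \eqref{qq}, $q(t)-q(t')\ge cr^\alpha(t-t')$. It follows that
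$q'\ge cr^\alpha$ almost everywhere on $S$.

We integrate by parts in $\tau$, and then average over $\f^\circ$. Since
$0\le q\le F$ and $\E q(\tau)\le4Fr$, we get, for all $\theta>0$,
\begin{equation}
 cr^\alpha\,\P(\Theta(0,r))\le\E q'(\tau)=\E[\xi_rq(\tau)]
 \le4Fr\theta+CFe^{-c\theta^2}.
\end{equation}
Take $\theta$ to be a large multiple of $\sqrt{\log(1/r)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dim}]
In view of Proposition \ref{pr:LB}(1), it remains to bound the upper Minkowski
dimension and, when $\alpha<0$, the cardinality.

Suppose first that $d\ge2s$. By Proposition \ref{pr:UB}, the expected number of
$z\in G_n$ for which $B(z,r_n)$ meets $\cC$ is at most $C_Fn2^{n\alpha}$. By
Markov's inequality and the Borel--Cantelli lemma, this number is a.s.\
$O(n^32^{n\alpha})$. So the upper Minkowski dimension is at most $\alpha$.

Suppose now that $d<2s$. Let $E$ be a nonempty subset of $\cC$ whose points are
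at mutual distances at least $r_n$. It cuts the circle into $\#E$ arcs, of
which at most $8$ have length at least $1/8$. Consider an arc with length in
$[r_j,2r_j[$, where $4\le j\le n$. Let $r:=r_j/4$, and let $z\in r\Z/\Z$ be
within distance $r$ of its left endpoint. Then $\Theta(z,r)$ occurs. For a
given $j$, different arcs give different points $z$. Hence $\#E\le Y_n$, where
\begin{equation}
 Y_n:=8+\sum_{j=4}^n\ \sum_{z\in r_{j+2}\Z/\Z}{\bf 1}_{\Theta(z,r_{j+2})}.
\end{equation}
By Lemma \ref{lem:pair},
\[
 \E Y_n\le8+C_F\sum_{j\le n}2^{j\alpha}\sqrt j .
\]
If $\alpha\ge0$, the Borel--Cantelli lemma shows, as before, that the upper
Minkowski dimension is at most $\alpha$. If $\alpha<0$, then
$\#\cC\le\sup_nY_n$, and this has finite expectation by monotone convergence.
\end{proof}

\appendix

\section{Appendix: The obstacle problem with a continuous obstacle}\label{app}

We verify the properties of \eqref{op} that were used above. The construction
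is the classical one by least supersolutions; compare \textsc{Silvestre}
\cite{Silvestre}.

\begin{proposition}
For every $\f\in C(\T)$, the problem \eqref{op} has a unique continuous
solution $u$. It satisfies \eqref{super}. The map $\f\mapsto u$ preserves
order, and commutes with translations and with the addition of constants.
\end{proposition}

\begin{proof}
Write $L:=(-\Delta)^s$. Let $\cS$ be the set of $v\in C(\T)$ such that
$P_tv\le v+Ft$ for all $t>0$. Because
$v-P_tv+Ft=\int_0^tP_\tau(Lv+F)\,d\tau$ in the sense of distributions, a
continuous function $v$ belongs to $\cS$ if and only if $Lv+F\ge0$. Define
\begin{equation}
 u(x):=\inf\{v(x):v\in\cS,\ v\ge\f\}.
\end{equation}
The map $\f\mapsto u$ clearly has the three stated properties. They imply that
$\|u(\cdot+y)-u\|_\infty\le\|\f(\cdot+y)-\f\|_\infty$, so $u$ is continuous.
Taking the infimum over $v$ in $P_tu\le P_tv\le v+Ft$, we see that $u\in\cS$.
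Thus $\mu:=Lu+F$ is a nonnegative measure of mass $F$.

Suppose that $\mu$ is not supported by $\cC$. Then there are $\rho\in\,]0,1/8[$
and $x\in\T$ such that $u>\f$ on $B(x,2\rho)$, and such that the restriction
$\nu$ of $\mu$ to $B(x,\rho)$ is not zero. Start the process generated by $-L$
at $0$, and stop it when it leaves $B(\rho)$. Let $g$ be the density of its
expected occupation measure, and let $\varpi$ be the law of its final position.
By Dynkin's formula, $Lg=\delta_0-\varpi$. Hence, almost everywhere,
\begin{equation}
 0\le g*\nu\le g*\mu=u-\varpi*u+F\int g\,dx .
\end{equation}
So $g*\nu$ is bounded, and it vanishes outside $B(x,2\rho)$. For small
$\e\in\,]0,1[$, the function $v:=u-\e g*\nu$ satisfies $v\ge\f$ a.e., and
\[
 Lv+F=\mu-\e\nu+\e\,\varpi*\nu\ge0 .
\]
For $t>0$, the function $P_tv+\|P_t\f-\f\|_\infty$ belongs to $\cS$ and
dominates $\f$. It therefore dominates $u$. Integrating and letting
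$t\downarrow0$, we obtain $\int u\,dx\le\int v\,dx$, which is false. This
proves that $u$ solves \eqref{op}.

Finally, let $u$ and $u'$ be two continuous solutions with the same obstacle.
The identities \eqref{green} and \eqref{compl} apply to them, and give
$\cE(u'-u)\le0$. So $u'-u$ is constant. Both functions lie above $\f$ and touch
it, and hence this constant is zero.
\end{proof}

\end{document}
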